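\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,left=27mm,right=27mm,top=26mm,bottom=27mm]{geometry}
\usepackage{microtype}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{The two color Ramsey number of $K_{t,t,t}$ is at most $4^{t+o(t)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $r_q(H)$ denote the $q$-color Ramsey number of a graph $H$. We prove that $r_2(K_{t,t,t})\le 4^{t+o(t)}$. More generally, for $q\in\{2,3\}$ we show that $r_q(K_{a,b,c})\le q^{(1+o(1))(a+b)}c$ as $a+b\to\infty$, and this is sharp whenever $c/(a+b)\to\infty$. We also show that a tripartite graph of triangle density $\gamma$ with classes of size $\gamma^{-(1+o(1))t}$ contains $K_{t,t,t}$. This is Nikiforov's blow-up theorem for triangles, with the same leading constant that the K\H{o}v\'ari--S\'os--Tur\'an theorem gives for edges.
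\end{abstract}
\maketitle

\noindent\textbf{AI disclosure.}
This paper was produced by an AI system and has not been checked by a human.

\section{Introduction}

For a graph $H$, let $r_q(H)$ be the least $n$ for which every $q$-coloring of the edges of $K_n$ has a monochromatic $H$. Let $b_q(t)$ be the analogous number for $K_{t,t}$ inside $K_{n,n}$. The count of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST} gives $b_2(t)=O(t2^t)$. Conlon~\cite{Conlon08} reduced the factor $t$ to $\log t$, and Mubayi~\cite{Mubayi} and Person~\cite{Person1} independently removed it. Person~\cite{Person2} has since shown that $b_2(t)\le 2^{t-(\log_2t)^2/1000}$ for large $t$. All of these come from density statements: edge density $p$ forces $K_{t,t}$ once the classes have $p^{-(1+o(1))t}$ vertices.

This exponent is the one at which a vertex-by-vertex embedding into a \emph{random} graph stops, since the last vertex must be joined to $t$ earlier ones. One would like to know whether this greedy threshold is valid in every coloring also for graphs that are not bipartite. For cliques that would mean $r_2(K_t)\le 2^{t+o(t)}$, which is far from the known bounds~\cite{CGMS,GNNW,CFW}. Here we settle the first non-bipartite case, that of complete tripartite graphs. The greedy threshold for $K_{t,t,t}$ is $q^{2t}$.

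Two lines of earlier work bear on this case. The first concerns books, that is, cliques of order $k$ with $c$ common neighbors. Such a book contains $K_{a,b,c}$ when $a+b=k$. Its two color Ramsey number is at most $4^kc$ (see~\cite{Conlon19}), which gives $r_2(K_{t,t,t})\le t16^t$. Conlon~\cite{Conlon19} showed that it is $(1+o(1))2^kc$ when $k$ is fixed and $c\to\infty$. Books with exponentially many pages are central to~\cite{CGMS,BBCGHMST}. Our results need no lower bound on $c$.

The second line starts from Nikiforov's theorem~\cite{Nikiforov} that triangle density $\gamma$ forces $K_{t,t,t}$ with $t\ge c(\gamma)\log n$. His $c(\gamma)$ is polynomial in $\gamma$. It was improved by Fox, Luo and Wigderson~\cite{FLW}, and then to $\gamma^{1/2+o(1)}$ by Fox, Wigderson and Zhou~\cite{FWZ}. For blow-ups of triangle-free graphs, Gir\~ao, Hunter and Wigderson~\cite{GHW} obtained the optimal order $1/\log(1/\gamma)$.

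Our main result is an embedding theorem. Call a pair $(V_i,V_j)$ of density $d$ \emph{$\delta$-uniform} if $|e(X,Y)-d|X||Y||\le\delta|V_i||V_j|$ for all $X\subseteq V_i$ and $Y\subseteq V_j$. Logarithms are natural. Put
\[
 \kappa(p)=\min\Bigl\{\frac{1-p}{2p},\ 2\log\frac1p\Bigr\}\qquad(0<p\le1).
\]

\begin{theorem}[Embedding bound]\label{thm:main}
Let $p_{12},p_{13},p_{23}\in(0,1]$, let $\eps>0$, and put $\kappa=\kappa(p_{12})$. There are $\delta>0$ and $k_0$ such that the following holds for all positive integers $a,b$ with $k=a+b\ge k_0$. Let $G$ be a tripartite graph in which each pair $(V_i,V_j)$ of classes is $\delta$-uniform with density at least $p_{ij}$. If
\[
 |V_1|\ge \e^{\kappa a+\eps k}p_{12}^{-b}
 \qquad\text{and}\qquad
 |V_2|\ge \e^{\kappa b+\eps k}p_{12}^{-a},
\]
then $G$ contains a $K_{a,b}$, with $a$ vertices in $V_1$ and $b$ in $V_2$, that has at least $\e^{-\eps k}p_{13}^ap_{23}^b|V_3|$ common neighbors in $V_3$.
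\end{theorem}

Up to the factor $\e^{-\eps k}$, this is the number of common neighbors expected in a random graph. The two results of the abstract follow quickly.

\begin{corollary}\label{cor:ramsey}
Let $q\in\{2,3\}$ and $\eps>0$. If $a+b$ is sufficiently large, then for every $c\ge1$,
\[
 r_q(K_{a,b,c})\le q^{(1+\eps)(a+b)}c .
\]
In particular, $r_2(K_{t,t,t})\le4^{t+o(t)}$ and $r_3(K_{t,t,t})\le9^{t+o(t)}$.
\end{corollary}
\begin{proof}
The multicolor regularity lemma (see~\cite{KS}) and Tur\'an's theorem give $r_q(K_3)$ disjoint sets of size $\Omega(n)$ that are pairwise $\delta$-uniform in every color. Color each pair of sets by its most frequent color. Three of the sets then have all densities at least $1/q$ in the same color. Since $\kappa(1/2)=1/2<\log2$ and $\kappa(1/3)=1<\log3$, Theorem~\ref{thm:main} applies with $p_{ij}=1/q$ and with $\eps/2$ in place of $\eps$.
\end{proof}

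\begin{corollary}\label{cor:density}
Let $0<\gamma<1$ and $\eps>0$, and let $t$ be sufficiently large. Every tripartite graph with classes of size $n\ge\gamma^{-(1+\eps)t}$ and at least $\gamma n^3$ triangles contains $K_{t,t,t}$.
\end{corollary}
\begin{proof}
Put $\gamma_0=\gamma^{1+\eps/2}$. The regularity lemma and the triangle counting lemma give three pairwise $\delta$-uniform sets of size $\Omega(n)$ whose densities have product at least $\gamma^{1+\eps/4}$. Round the densities down to numbers $p_{ij}$ from a fixed finite set, so that $p_{12}p_{13}p_{23}\ge\gamma_0$ and a single $\delta$ serves in Theorem~\ref{thm:main}. Label the sets so that $p_{12}$ is the largest. Then $\e^{\kappa}/p_{12}\le p_{12}^{-3}\le1/\gamma_0$ and $p_{13}p_{23}\ge\gamma_0$. Apply the theorem with $a=b=t$ and a sufficiently small error parameter.
\end{proof}

If two of the three pairs are complete, Corollary~\ref{cor:density} becomes the bipartite density statement above. Hence its exponent cannot be lowered without lowering the K\H{o}v\'ari--S\'os--Tur\'an exponent. We have not been able to do the latter, and this paper does not improve the bounds on $b_2(t)$. Also, because we use the regularity lemma, our error terms are much weaker than the absolute constants in~\cite{Mubayi,Person1}.

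\subsection{Organization of the paper}
Section~\ref{sec:aux} contains a weighted regularity lemma and an inequality for inner products. Section~\ref{sec:overview} explains the argument, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Section~\ref{sec:closing} gives the matching lower bound and further consequences.

\section{Auxiliary lemmas}\label{sec:aux}

All probability spaces are finite, and norms and inner products of functions refer to the given measures. A kernel $K$ acts by $(Ku)(x)=\E_{x'}K(x,x')u(x')$. Put
\[
 \|K\|_\square=\max\{|\langle u',Ku\rangle|:|u|,|u'|\le1\}.
\]
If $|K|\le1$, then $\|K\|_\op^4\le\operatorname{tr}(KK^*)^2\le\|K\|_\square$. We write $G_{ij}$ for the adjacency kernel between $V_i$ and $V_j$. For measures on the classes, a pair of subsets is \emph{$\eta$-regular} if the adjacency kernel minus its mean has $\square$-norm at most $\eta$ under the conditioned measures.

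\begin{lemma}[Szemer\'edi's regularity lemma, weighted form]\label{lem:reg}
For all $\eta>0$ and $M_0$ there is $M$ with the following property. Suppose each class of a tripartite graph carries a probability measure and a partition into at most $M_0$ parts. Then these partitions have refinements with at most $M$ cells each such that, for all $i<j$, the pairs of cells that are not $\eta$-regular have total measure at most $\eta$.
\end{lemma}

The usual proof (see~\cite{KS}) works for any measures. While the conclusion fails, refining by the $\pm1$-valued witnesses raises the mean square density by at least $\eta^3$.

The next lemma says that negative inner products along the edges of a bipartite graph force large inner products within its classes.

\begin{lemma}[Two-class inequality]\label{lem:two}
Given $d_0,\eta>0$ and constants $C_1,C_2,\dots$, there are $R,\zeta>0$ for which the following holds. Let $\Omega_1,\Omega_2$ be probability spaces. Assign a Euclidean vector $u_v$ to every point $v$ of either space, with mean zero on each space, and put $X(v,x)=\langle u_v,u_x\rangle$. Let $\mathcal E\subseteq\Omega_1\times\Omega_2$ have measure $d\ge d_0$. Assume that for $i=1,2$:
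\begin{enumerate}
\item[(i)] $\E_{x\in\Omega_i}|X(v,x)|^r\le C_r$ for all $r$ and all $v\in\Omega_1\cup\Omega_2$;
\item[(ii)] the restriction of $X$ to $\Omega_i\times\Omega_i$ has operator norm at most $\zeta$;
\item[(iii)] the degree function of $\mathcal E$ on $\Omega_i$ is within $\zeta$ of $d$ in $L^1$.
\end{enumerate}
For $v\in\Omega_i$ let $Z_v=\E_{x\in\Omega_i}\e^{\min\{X(v,x),R\}}$, and put $A_i=\kappa(d)+\eta+\E_{v\in\Omega_i}\log Z_v$. Then $A_1,A_2>0$ and
\[
 P:=-\E[X\mid\mathcal E]\le\sqrt{A_1A_2}.
\]
\end{lemma}

\begin{proof}
We choose an integer $J$ large, then $R$ large, then $\zeta$ small. In this proof $o(1)$ denotes a quantity that these choices make arbitrarily small. Put $\Lambda_i=\E_{v\in\Omega_i}\log Z_v$ and $E_m(z)=\sum_{r\le m}z^r/r!$. By Jensen's inequality, $\log Z_v\ge-C_2/R$. Thus $Z_v\ge1/2$ and $A_i>0$.

For $0<\theta\le1$ define the tensors $M^i_r(\theta)=\E_{v\in\Omega_i}\,Z_v^{-\theta/2}(\sqrt\theta\,u_v)^{\otimes r}$. We claim that
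\begin{equation}\label{eq:fock}
 \sum_{r\le2J+1}\frac{\|M^i_r(\theta)\|^2}{r!}
 =\E_{v,x\in\Omega_i}(Z_vZ_x)^{-\theta/2}E_{2J+1}(\theta X(v,x))\le1+o(1).
\end{equation}
By (i), the pairs with $X>R$ contribute $O_J(1/R)$. For the other pairs use $E_{2J+1}(z)\le\e^z$ and $(Z_vZ_x)^{-\theta/2}\le(Z_v^{-\theta}+Z_x^{-\theta})/2$. By symmetry, their contribution is at most $\E(\e^{\min\{X,R\}}/Z_v)^\theta$, which is at most $1$ by Jensen's inequality.

\step{The case $\kappa(d)=(1-d)/(2d)$.}
Let $\Sigma_i=\E_{v\in\Omega_i}u_vu_v^{\mathsf T}$ and $\sigma_i^2=\operatorname{tr}\Sigma_i^2$. The function $w(v)=\langle u_v,\Sigma_iu_v\rangle=\E_xX(v,x)^2$ on $\Omega_i$ is at most $C_2$ and has mean $\sigma_i^2$. Let $\xi$ be a centered Gaussian vector with covariance $\Sigma_i$, and put $Y_r=\E\,\xi^{\otimes2r}$. The formula for Gaussian moments gives
\[
 \sum_{r\le J}\frac{\langle M^i_{2r}(1),Y_r\rangle}{(2r)!}=\E_vZ_v^{-1/2}E_J(w(v)/2),
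 \qquad
 \sum_{r\le J}\frac{\|Y_r\|^2}{(2r)!}=\E\,E_J(\langle\xi,\Sigma_i\xi\rangle/2).
\]
By (ii), all eigenvalues of $\Sigma_i$ are at most $\zeta$. So $\langle\xi,\Sigma_i\xi\rangle$ has mean $\sigma_i^2$, and each of its higher cumulants is $O(\zeta^2)$. Hence the second sum is at most $\e^{\sigma_i^2/2}+o(1)$. Cauchy--Schwarz and~\eqref{eq:fock} yield
\[
 \E_vZ_v^{-1/2}\e^{w(v)/2}\le(1+o(1))\e^{\sigma_i^2/4},
\]
and Jensen's inequality gives $\Lambda_i\ge\sigma_i^2/2-o(1)$. With $\chi=\sqrt{(1-d)/d}$, we obtain $\chi\sigma_i\le\chi^2/2+\sigma_i^2/2\le A_i$. Finally, on $\Omega_1\times\Omega_2$ we have $\E X=0$ and $\E X^2=\operatorname{tr}\Sigma_1\Sigma_2\le\sigma_1\sigma_2$. Therefore
\[
 P=-\tfrac1d\,\E(\mathbf 1_{\mathcal E}-d)X\le\chi\sqrt{\sigma_1\sigma_2}\le\sqrt{A_1A_2}.
\]

\step{The case $\kappa(d)=2\log(1/d)$.}
We may assume $A_1\ge A_2$. Put $\theta=A_2/A_1$. Cauchy--Schwarz and~\eqref{eq:fock} give
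\[
 \E_{v\in\Omega_1,\,x\in\Omega_2}Z_v^{-\theta/2}Z_x^{-1/2}E_{2J}(-\sqrt\theta X)
 =\sum_{r\le2J}\frac{(-1)^r\langle M^1_r(\theta),M^2_r(1)\rangle}{r!}\le1+o(1).
\]
The polynomial $E_{2J}$ is positive, so we may restrict the expectation to $\mathcal E$ and apply Jensen's inequality there. We have $\log E_{2J}(z)\ge\min\{z,0\}$, and $\log E_{2J}(z)\to z$ locally uniformly. Since $\E[X^2\mid\mathcal E]\le C_2/d_0$, it follows that
\[
 \E[\log E_{2J}(-\sqrt\theta X)\mid\mathcal E]\ge\sqrt\theta P-o(1).
\]
By (iii), conditioning on $\mathcal E$ changes the means of $\log Z_v$ and $\log Z_x$ by $O(R\zeta)$. Hence
\[
 2\sqrt\theta P\le2\log(1/d)+\Lambda_2+\theta\Lambda_1+o(1)\le A_2+\theta A_1=2A_2,
\]
as required.
\end{proof}

\section{Proof overview}\label{sec:overview}

We grow the biclique one vertex at a time and keep a probability measure on the candidates in each class. Choosing $v\in V_1$ restricts the second and third measures to $N(v)$. On average this changes the density between these two classes by a multiple of the signed triangle count $\tau$. Convexity says nothing about the sign of $\tau$. A negative $\tau$ of order $1/k$ is invisible to the regularity lemma, yet over $k$ steps it changes the density by a constant and costs an exponential factor. Geometric random graphs such as those in~\cite{MSX} behave in this way.

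The remedy is to reweight the class \emph{from which $v$ was taken} toward vertices having many common neighbors with $v$. This raises the densities at that class. Lemma~\ref{lem:two} shows that for at least one of $V_1,V_2$ the gain makes up for the loss, at an entropy cost of $\kappa$. These two classes can afford the cost. In the balanced case each of them is restricted to a neighborhood only $t$ times, while $V_3$ is restricted $2t$ times.

The computation needs the three pairs to stay quasirandom at scale $1/k$. We arrange this by passing, before each step, to measures that minimize a potential. The potential penalizes lost entropy, low densities and irregular degrees.

Several ingredients have precedents. Maintaining densities while growing a spine, and exploiting the positivity of moments of inner products, come from~\cite{CGMS,BBCGHMST}. Potentials combining size and density appear in~\cite{GNNW,Mubayi}, and a Gaussian comparison is used for diagonal Ramsey numbers in~\cite{CFW}. The first case of Lemma~\ref{lem:two} is related to the Welch bound~\cite{Welch}, and the second to the positivity of Sinkhorn divergences~\cite{Feydy}.

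\section{Proof of the embedding bound}\label{sec:proof}

Put $\ell_{ij}=\log(1/p_{ij})$ and $\eps_0=\eps/4$. Choose $Q\ge1$ so large that $\sqrt{5/Q}\le\eps_0$ and
\begin{equation}\label{eq:Q}
 d\ge p_{ij}-2\sqrt{5/Q}\quad\Longrightarrow\quad d\ge\e^{-\ell_{ij}-\eps_0},
 \quad\text{and also }\kappa(d)\le\kappa+\eps_0\text{ if }ij=12.
\end{equation}
Put $T=4Q$. Next choose $L$ large and $\lambda>0$ small in terms of $Q$ and $\eps$, and then choose $\delta$ small. Asymptotic notation refers to $k\to\infty$, and implied constants may depend on these choices. Throughout, $\{i,j,l\}=\{1,2,3\}$.

\step{States and the potential.}
Suppose that $S_1\subseteq V_1$ and $S_2\subseteq V_2$ form a biclique, with $|S_1|=a'\le a$ and $|S_2|=b'\le b$. The \emph{candidates} in $V_i$ are its unused vertices that are adjacent to all chosen vertices outside $V_i$. Define allowances $s_1,s_2,s_3$ by
\begin{align*}
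 ks_1&=(\kappa+\eps_0)a'+(\ell_{12}+\eps_0)b',\\
 ks_2&=(\ell_{12}+\eps_0)a'+(\kappa+\eps_0)b',\\
 ks_3&=(\ell_{13}+\eps_0)a'+(\ell_{23}+\eps_0)b'.
\end{align*}
A \emph{state} is a triple $\alpha$ of probability measures $\alpha_i$ on the candidates in $V_i$. For $x$ in the support of $\alpha_i$, put
\[
 h_i(x)=\tfrac1k\log\bigl(|V_i|\alpha_i(x)\bigr),\qquad d_{ij}(x)=\alpha_j(N(x)).
\]
Let $\bar h_i\ge0$ and $\bar d_{ij}=\bar d_{ji}$ be the means of these functions. Put $g_{ij}=d_{ij}-\bar d_{ij}$ and $y_i=(h_i-\bar h_i,g_{ij},g_{il})$. Write
\[
 G_{ij}(x,x')=\bar d_{ij}+g_{ij}(x)+g_{ji}(x')+f_{ij}(x,x').
\]
Then $|f_{ij}|\le2$, and all row and column means of $f_{ij}$ vanish. With $\psi_{ij}(d)=1-d+Q(p_{ij}-d)_+^2$, define
\[
 \Psi(h,d)=Q\sum_i(h_i-s_i)_+^2+\sum_{i<j}\psi_{ij}(d_{ij}),
 \qquad
 F(\alpha)=\Psi(\bar h,\bar d)+L\sum_i\E_{\alpha_i}|y_i|^2 .
\]
The gradient of $\Psi$ is $2Q$-Lipschitz. A state is \emph{admissible} if $\|G_{ij}-\bar d_{ij}\|_\square\le\lambda$ for all $i<j$. Let $F^*$ be the minimum of $F$ over the compact set of admissible states.

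In the lemmas below we assume that admissible states exist and that $F^*\le5$, and we fix a minimizer $\alpha$. Then
\begin{equation}\label{eq:basic}
 \bar h_i\le s_i+\eps_0,\qquad \bar d_{ij}\ge p_{ij}-\sqrt{5/Q}.
\end{equation}
Put $\mu_i=\partial\Psi/\partial h_i$ and $m_{ij}=m_{ji}=-\partial\Psi/\partial d_{ij}$, evaluated at $(\bar h,\bar d)$. Write $\nabla_i=(\mu_i,-m_{ij},-m_{il})$. We have $0\le\mu_i\le5Q$ and $1\le m_{ij}\le3Q$.

\step{The minimizer is quasirandom.}
We first compare $\alpha$ with the cells of a regular partition.

\begin{lemma}\label{lem:cells}
Let $\beta$ be any state whose functions $h_i$ satisfy $\E_{\beta_i}h_i^2=O(1)$. There are partitions of the classes such that the kernels $W_{ij}$ of cell densities satisfy $\|G_{ij}-W_{ij}\|_\square=o(1)$ and
\[
 \E\exp\bigl(-T\Psi((h_i(x_i))_i,(W_{ij}(x_i,x_j))_{i<j})\bigr)\le\e^{-TF^*}+o(1),
\]
where the $x_i$ are drawn independently from the $\beta_i$.
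\end{lemma}
\begin{proof}
Fix $\eta<\lambda$. Partition each class by the value of $h_i$, using intervals of length $\eta$ in $[-1/\eta,1/\eta]$ and one remainder part. Apply Lemma~\ref{lem:reg}. Then $\|G_{ij}-W_{ij}\|_\square\le2\eta$. Outside a set of measure $O(\eta)$, the cells containing $x_1,x_2,x_3$ are pairwise $\eta$-regular, avoid the remainders, and have measure at least $\eta/M$. Conditioning on such cells gives an admissible state. It shifts each $h_i$ by $o(1)$, and its variance term is $O(\eta)$. Since $\e^{-T\Psi}$ is Lipschitz, the integrand at these points is at most $\e^{-TF^*}+O(\eta)+o(1)$. Elsewhere it is at most $1$. Now let $\eta\to0$ slowly.
\end{proof}

\begin{lemma}\label{lem:quasi}
The minimizer satisfies $\E|y_i|^2=o(1)$ and $\|G_{ij}-\bar d_{ij}\|_\square=o(1)$.
\end{lemma}
\begin{proof}
In this proof $c,C>0$ depend only on $Q$. Apply Lemma~\ref{lem:cells} to $\alpha$. Put
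\[
 K_{ij}=W_{ij}-\bar d_{ij},\qquad \mathcal V=\sum_i\E|y_i|^2,\qquad \Theta^2=\mathcal V+\sum_{i<j}\|K_{ij}\|_2^2.
\]
Split $\exp(-T(\Psi(h,W)-\Psi(\bar h,\bar d)))$ into six factors $\Gamma_i$ and $\Gamma_{ij}$, one for each term of $\Psi$. Since $L\mathcal V\le5$, Lemma~\ref{lem:cells} gives
\begin{equation}\label{eq:upper}
 \E\,\Gamma_1\Gamma_2\Gamma_3\Gamma_{12}\Gamma_{13}\Gamma_{23}\le\e^{-TL\mathcal V}+o(1)\le1-cL\mathcal V+o(1).
\end{equation}
Each factor lies in $[0,\e^{5T}]$. It is a $C$-Lipschitz function of $h_i-\bar h_i$ or of $K_{ij}$, with value $1$ at $0$. Thus every partial product $\Pi$ satisfies $\|\Pi-1\|_2\le C\Theta$. Since $T^2(\psi_{ij}')^2-T\psi_{ij}''\ge8Q^2$, the function $\e^{-T\psi_{ij}}$ is strongly convex on $[0,1]$. So
\[
 \Gamma_i\ge1-T\mu_i(h_i-\bar h_i)-C(h_i-\bar h_i)^2,
 \qquad
 \Gamma_{ij}\ge1+Tm_{ij}K_{ij}+cK_{ij}^2 .
\]
By symmetry, assume that $K_{12}$ has the largest $L^2$-norm. We remove the other five factors one at a time. By the first inequality, removing each $\Gamma_i$ costs at most $C\sqrt{\mathcal V}\,\Theta$. The row and column means of $K_{ij}$ have $L^2$-norm at most $\sqrt{\mathcal V}$, and $\|K_{ij}\|_\op\le\lambda^{1/4}$. Expanding $\Gamma_{12}$ and $\Gamma_{13}$ around $1$ therefore gives
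\[
 |\E\,\Gamma_{12}\Gamma_{13}K_{23}|\le C\sqrt{\mathcal V}\,\Theta+C\lambda^{1/4}\Theta^2,
 \qquad
 |\E\,\Gamma_{12}K_{13}|\le C\sqrt{\mathcal V}\,\Theta .
\]
These bound the cost of removing $\Gamma_{23}$ and then $\Gamma_{13}$. Finally, $\E\Gamma_{12}\ge1+c(\Theta^2-\mathcal V)$. For small $\lambda$, the left side of~\eqref{eq:upper} is thus at least $1+c\Theta^2-C\mathcal V$. For large $L$ this forces $\Theta=o(1)$, and the lemma follows.
\end{proof}

\step{Changing the measures.}
Let $\rho_i$ be probability densities with respect to $\alpha_i$, and put $\beta_i=\rho_i\alpha_i$. Define
\[
 D_i=\E_{\beta_i}\log\rho_i,\qquad B_{ij}=\langle\rho_i,f_{ij}\rho_j\rangle,\qquad
 \Delta_i=(k^{-1}\log\rho_i,\ f_{ij}\rho_j,\ f_{il}\rho_l).
\]
Let $\Delta_i^*$ consist of the last two coordinates of $\Delta_i$. By direct substitution, passing from $\alpha$ to $\beta$ has the following effect:
\begin{equation}\label{eq:change}
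\begin{aligned}
 y_i&\longmapsto y_i+\Delta_i-\E_{\beta_i}(y_i+\Delta_i),\\
 \bar h_i&\longmapsto\bar h_i+\E_{\beta_i}(h_i-\bar h_i)+D_i/k,\\
 \bar d_{ij}&\longmapsto\bar d_{ij}+\E_{\beta_i}g_{ij}+\E_{\beta_j}g_{ji}+B_{ij}.
\end{aligned}
\end{equation}
By Lemma~\ref{lem:quasi}, all sufficiently small perturbations of $\alpha$ are admissible, so the derivative of $F$ along each of them vanishes. By~\eqref{eq:change}, this says that on the support of $\alpha_i$,
\begin{equation}\label{eq:gibbs}
 \nabla_i\cdot y_i+L|y_i|^2+\frac{2L}k(h_i-\bar h_i)+2L\sum_{j\ne i}f_{ij}g_{ji}=L\,\E|y_i|^2 .
\end{equation}
The constant on the right is found by taking means. By Lemma~\ref{lem:quasi}, the right side and the functions $f_{ij}g_{ji}$ are uniformly $o(1)$. Thus $|y_i|\le|\nabla_i|/L+o(1)$. For large $L$ we get, at every point of the support,
\begin{equation}\label{eq:pointwise}
 |y_i|\le\eps_0,\qquad \nabla_i\cdot y_i+L|y_i|^2=o(1).
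\end{equation}
Together with~\eqref{eq:basic} and the assumed sizes of $V_1$ and $V_2$, this gives
\begin{equation}\label{eq:atoms}
 \alpha_i(x)\le\e^{k(s_i+2\eps_0)}/|V_i|\quad\text{for all }i,
 \qquad \alpha_1(x),\ \alpha_2(x)\le\e^{-\eps_0k}.
\end{equation}

\begin{lemma}\label{lem:typical}
There is $\eta_k=o(1)$ such that $\alpha_i\{|y_i|>\eta_k\}\le\e^{-2\sqrt k}$ for each $i$.
\end{lemma}
\begin{proof}
It suffices to prove the bound for every fixed $\eta>0$ and large $k$. Suppose, say, that $I=\{|y_1|>\eta\}$ has larger measure. Condition $\alpha_1$ on $I$, which shifts $h_1$ by $o(1)$, and apply Lemma~\ref{lem:cells} to the resulting state. We bound the expectation in that lemma from below.

By Lemma~\ref{lem:quasi}, we may replace $h_2$ and $h_3$ by their means, with error $o(1)$. Bound $\e^{-T\psi_{23}(W_{23})}$ below by its tangent at $\bar d_{23}$. The linear term contributes $o(1)$, because $\|W_{23}-\bar d_{23}\|_\square=o(1)$ and, for fixed $x_1$, the other factors are bounded functions of $x_2$ alone or of $x_3$ alone. Jensen's inequality in $x_2$ and in $x_3$ then replaces $W_{12}$ and $W_{13}$ by their row means. These are $d_{12}(x_1)$ and $d_{13}(x_1)$, up to $o(1)$ in $L^1$.

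The argument of $\Psi$ is now $(\bar h,\bar d)$ with $y_1(x_1)$ added to three coordinates. By~\eqref{eq:pointwise}, the value of $\Psi$ there is at most
\[
 \Psi(\bar h,\bar d)+\nabla_1\cdot y_1+Q|y_1|^2\le F^*-(L-Q)\eta^2+o(1).
\]
This contradicts Lemma~\ref{lem:cells}.
\end{proof}

Call a vertex of the support of $\alpha_i$ \emph{typical} if $|y_i|\le\eta_k$ there.

\begin{lemma}\label{lem:expand}
If $\e\le N\le\e^{\sqrt k}$ and all $\rho_i\le2N$, then
\begin{multline*}
 F(\beta)-F(\alpha)\le\frac1k\sum_i\mu_iD_i-\sum_{i<j}m_{ij}B_{ij}+o\Bigl(\frac{\log N}k\Bigr)\\
 +O\Bigl(\sum_i\E_{\alpha_i}(1+\rho_i)\bigl(\eta_k|\Delta_i^*|+|\Delta_i^*|^2\bigr)\Bigr).
\end{multline*}
\end{lemma}
\begin{proof}
Use~\eqref{eq:change}. The Taylor remainder of $\Psi$ is at most
\[
 3Q\sum_i\bigl(|\E_{\beta_i}y_i|^2+|\E_{\beta_i}\Delta_i|^2\bigr)
 \le\sum_i\bigl(6Q\,|\E_{\beta_i}(y_i+\Delta_i)|^2+9Q\,\E_{\beta_i}|\Delta_i|^2\bigr).
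\]
The new variance term is $L\sum_i\bigl(\E_{\beta_i}|y_i+\Delta_i|^2-|\E_{\beta_i}(y_i+\Delta_i)|^2\bigr)$. Since $L\ge6Q$, the difference $F(\beta)-F(\alpha)$ exceeds the two main terms by at most
\[
 \sum_i\bigl\langle\rho_i-1,\nabla_i\cdot y_i+L|y_i|^2\bigr\rangle
 +O\Bigl(\sum_i\E_{\beta_i}\bigl(|y_i||\Delta_i|+|\Delta_i|^2\bigr)\Bigr).
\]
By~\eqref{eq:gibbs}, the first sum equals
\[
 -\frac{2L}k\sum_i\E_{\beta_i}(h_i-\bar h_i)-2L\sum_{i\ne j}\langle g_{ji},f_{ji}\rho_i\rangle .
\]
Here $f_{ji}\rho_i$ is a coordinate of $\Delta_j^*$. By Lemma~\ref{lem:typical} and~\eqref{eq:pointwise}, atypical vertices contribute $O(\e^{-\sqrt k})$ to each term involving $y_i$. At all other vertices $|y_i|\le\eta_k$. It remains to note that $\E_{\beta_i}|\log\rho_i|^r=O((\log N)^r)$ for $r=1,2$.
\end{proof}

\step{Quasirandomness at scale $1/k$.}
Minimality now gives much stronger bounds than Lemma~\ref{lem:quasi}.

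\begin{lemma}\label{lem:fine}
For each fixed $r\ge1$ and all functions $|u|\le1$, we have $\|f_{ij}u\|_r=O_r(1/k)$. Moreover, $\|f_{ij}\|_\op^2=o(1/k)$.
\end{lemma}
\begin{proof}
Let $\omega$ be the least number such that $\langle\phi,f_{ij}u\rangle\le\omega\log N$ whenever
\[
 i\ne j,\qquad |u|\le1,\qquad \|\phi\|_1\le1,\qquad |\phi|\le N,\qquad \e\le N\le\e^{\sqrt k}.
\]
The inner product is at most $\min\{2,N\|f_{ij}\|_\square\}$, so $\omega=o(1)$ by Lemma~\ref{lem:quasi}. Taking for $\phi$ the normalized, signed indicator of a level set shows that
\begin{equation}\label{eq:tail}
 \alpha_i\{|f_{ij}u|>\omega z\}\le\e^{-z}\qquad(1\le z\le\sqrt k).
\end{equation}
In particular, $\|f_{ij}u\|_2^2=O(\omega^2+\e^{-\sqrt k})$.

We show that $\omega=O(1/k)$. Take an extremal choice of $i,j,\phi,u,N$. Passing to the positive or negative part of $\phi$, and changing the sign of $u$ if needed, we may assume $\phi\ge0$ and $\langle\phi,f_{ij}u\rangle\ge\frac12\omega\log N$. For a small constant $\sigma>0$, put
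\[
 \rho_i=1+\sigma^2(\phi-\E\phi),\qquad \rho_j=1+\sigma(u-\E u),\qquad \rho_l=1.
\]
Each measure moves by $O(\sigma)$ in total variation, so $\beta$ is admissible. All $D$'s are $O(\log N)$. We have $B_{ij}\ge\frac12\sigma^3\omega\log N$, and the other two $B$'s vanish.

The nonzero coordinates of the vectors $\Delta^*$ are $\sigma f_{ij}u$, $\sigma f_{lj}u$, $\sigma^2f_{ji}\phi$ and $\sigma^2f_{li}\phi$. By the definition of $\omega$, the quantities $\|f_{ji}\phi\|_1$, $\|f_{li}\phi\|_1$ and $\langle\phi,|f_{ij}u|\rangle$ are at most $\omega\log N$. Also, the four functions $f_{ij}u$, $f_{lj}u$, $f_{ji}\phi$, $f_{li}\phi$ are bounded by $2$. Hence the last error term in Lemma~\ref{lem:expand} is $(O(\sigma^4)+o(1))\,\omega\log N+o(1/k)$. Minimality of $\alpha$ gives
\[
 0\le O\Bigl(\frac{\log N}k\Bigr)-\Bigl(\frac{\sigma^3}2-O(\sigma^4)-o(1)\Bigr)\omega\log N .
\]
For small $\sigma$ this yields $\omega=O(1/k)$, and the first assertion follows from~\eqref{eq:tail}.

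For the second assertion write $f=f_{ij}$ and $u_v=f[f(v,\cdot)]$. Then $\|f\|_\op^6\le\operatorname{tr}(ff^*)^3=\E_v\|f^*u_v\|_2^2$. By~\eqref{eq:tail}, we have $|u_v|=O(k^{-1}\log k)$ outside a set of measure $k^{-10}$. The first assertion now gives $\|f^*u_v\|_2=O(k^{-2}\log k)$. So $\|f\|_\op^2\le k^{-4/3+o(1)}$.
\end{proof}

\step{Adding a vertex.}
We can now apply the two-class inequality.

\begin{lemma}\label{lem:step}
If $a'<a$ and $b'<b$, then a candidate can be added to $S_1$ or to $S_2$ so that the new pair has an admissible state of potential at most $F^*+1/k$.
\end{lemma}
\begin{proof}
Fix a small constant $\eta>0$. Put $\nu_i=\mu_i+\eta$ and $\tilde f_{ij}=\sqrt{m_{ij}/\bar d_{ij}}\,f_{ij}$. Let $\Omega_i$ be the support of $\alpha_i$, and let $\mathcal E$ be the set of edges between $\Omega_1$ and $\Omega_2$. In $L^2(\alpha_1)\oplus L^2(\alpha_2)\oplus L^2(\alpha_3)$ define
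\begin{align*}
 u_v&=\sqrt{k/\nu_1}\,\bigl(0,\ \tilde f_{12}(v,\cdot),\ \tilde f_{13}(v,\cdot)\bigr)&&(v\in\Omega_1),\\
 u_v&=\sqrt{k/\nu_2}\,\bigl(\tilde f_{21}(v,\cdot),\ 0,\ \tilde f_{23}(v,\cdot)\bigr)&&(v\in\Omega_2).
\end{align*}
These vectors have mean zero on each space. Lemma~\ref{lem:fine} gives hypotheses (i) and (ii) of Lemma~\ref{lem:two}, and Lemma~\ref{lem:quasi} gives (iii). So that lemma applies, with a constant $R$.

Put $\tau=\E f_{12}(x_1,x_2)f_{13}(x_1,x_3)f_{23}(x_2,x_3)$ and
\[
 P_1=-\frac{k\,m_{23}\tau}{\nu_1\bar d_{12}\bar d_{13}},\qquad
 P_2=-\frac{k\,m_{13}\tau}{\nu_2\bar d_{12}\bar d_{23}} .
\]
On $\Omega_1\times\Omega_2$, the kernel $X$ has zero row and column means. Hence $P=-\E[f_{12}X]/\bar d_{12}$. It follows that $P,P_1,P_2$ have the same sign and that $P^2=P_1P_2$. By Lemma~\ref{lem:two}, we have $P_1\le A_1$ or $P_2\le A_2$. The two cases are symmetric, so assume that $P_1\le A_1$.

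For a typical $v\in\Omega_1$, take
\[
 \rho_1(x)\propto\mathbf 1[x\ne v]\,\e^{\min\{X(v,x),R\}},\qquad
 \rho_j=\frac{G_{1j}(v,\cdot)}{d_{1j}(v)}\quad(j=2,3).
\]
Then $\beta$ is a state for the pair $(S_1\cup\{v\},S_2)$. The $\rho_i$ are bounded by a constant, so $\beta$ is admissible by Lemma~\ref{lem:quasi}. By Lemma~\ref{lem:fine}, the error terms in Lemma~\ref{lem:expand} are $o(1/k)$.

For $j=2,3$, we have $D_j\le\ell_{1j}+\eps_0$ by~\eqref{eq:Q} and~\eqref{eq:basic}. Also,
\[
 \rho_j=1+\frac{f_{1j}(v,\cdot)+g_{j1}}{d_{1j}(v)}=1+\frac{f_{1j}(v,\cdot)}{\bar d_{1j}}+r_j,
\]
where $r_j$ is bounded and is $o(1)$ at typical vertices. By Lemmas~\ref{lem:typical} and~\ref{lem:fine}, the functions $r_j$ contribute $o(1/k)$ to each $B$. Therefore
\begin{align*}
 k(m_{12}B_{12}+m_{13}B_{13})&=\nu_1\E_{\beta_1}X(v,\cdot)+o(1),\\
 \E_v\,k\,m_{23}B_{23}&=-\nu_1P_1+o(1).
\end{align*}
Here $\E_v$ averages over typical $v$. Omitting the atypical $v$ changes the average by $o(1)$. By~\eqref{eq:atoms} and the definition of $\rho_1$,
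\[
 0\le D_1\le\E_{\beta_1}X(v,\cdot)-\log Z_v+o(1).
\]
We insert these estimates into Lemma~\ref{lem:expand} and use $\mu_1\le\nu_1$. Since
\[
 P_1-\E_v\log Z_v\le\kappa(\bar d_{12})+\eta+o(1)\le\kappa+\eps_0+\eta+o(1),
\]
some typical $v$ satisfies
\[
 k\bigl(F(\beta)-F^*\bigr)\le\nu_1(\kappa+\eps_0+\eta)+\mu_2(\ell_{12}+\eps_0)+\mu_3(\ell_{13}+\eps_0)+o(1).
\]
So far $F(\beta)$ has been computed with the old allowances. Adding $v$ raises $ks_1,ks_2,ks_3$ by $\kappa+\eps_0$, $\ell_{12}+\eps_0$ and $\ell_{13}+\eps_0$, respectively. By~\eqref{eq:change}, each $\bar h_i$ has changed by only $o(1)$. So the new allowances lower $kF(\beta)$ by
\[
 \mu_1(\kappa+\eps_0)+\mu_2(\ell_{12}+\eps_0)+\mu_3(\ell_{13}+\eps_0)+o(1).
\]
What remains is $\eta(\mu_1+\kappa+\eps_0+\eta)+o(1)$, which is at most $1$ for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $S_1=S_2=\varnothing$. For small $\delta$, the uniform measures form an admissible state with $F\le4$. Apply Lemma~\ref{lem:step} until $a'=a$ or $b'=b$. This takes fewer than $k$ steps, so $F^*\le5$ throughout. By symmetry, assume that we end with $a'=a$, and let $\alpha$ be the final minimizer.

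Draw $b-b'$ vertices independently from $\alpha_2$. By~\eqref{eq:atoms}, for a given $x$ in the support of $\alpha_3$, the probability that they are distinct neighbors of $x$ is at least $(d_{32}(x)-k\e^{-\eps_0k})_+^{b-b'}$. By Jensen's inequality, \eqref{eq:basic} and~\eqref{eq:Q}, some $b-b'$ distinct candidates have a common neighborhood of $\alpha_3$-measure at least $\e^{-(\ell_{23}+\eps_0)(b-b')}$. Adding them to $S_2$ completes a $K_{a,b}$. By~\eqref{eq:atoms}, its number of common neighbors in $V_3$ is at least
\[
 \e^{-(\ell_{23}+\eps_0)(b-b')}\,\e^{-k(s_3+2\eps_0)}|V_3|=\e^{-3\eps_0k}p_{13}^ap_{23}^b|V_3| .\qedhere
\]
\end{proof}

\section{Concluding remarks and further consequences}\label{sec:closing}

As soon as one part is much larger than the other two, Corollary~\ref{cor:ramsey} has the correct exponent.

\begin{corollary}[Unbalanced graphs]
Let $q\in\{2,3\}$. If $a+b\to\infty$ and $c/(a+b)\to\infty$, then
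\[
 r_q(K_{a,b,c})=q^{(1+o(1))(a+b)}c .
\]
\end{corollary}
\begin{proof}
Only the lower bound is needed. Put $k=a+b$, fix $0<\eps<1$, and color the complete graph on $n=\lfloor q^{(1-\eps)k}c\rfloor$ vertices uniformly at random. The expected number of monochromatic copies of $K_{k,c}$ is at most
\[
 q\,n^k(\e n/c)^cq^{-kc}\le q\,(q^kc)^k(\e q^{-\eps k})^c=o(1).
\]
Since $K_{k,c}\subseteq K_{a,b,c}$, the bound follows.
\end{proof}

\begin{corollary}[More colors and other graphs]
For every fixed $q$, we have $r_q(K_{t,t,t})\le q^{3t+o(t)}$. Every $3$-colorable graph $H$ on $v$ vertices satisfies $r_2(H)\le2^{2v/3+o(v)}$.
\end{corollary}
\begin{proof}
For the first statement, repeat the proof of Corollary~\ref{cor:ramsey} with $\kappa(1/q)\le2\log q$. For the second, $H$ is contained in some $K_{a,b,v}$ with $a+b=\lceil2v/3\rceil$.
\end{proof}

For $K_{t,t,t}$ a random coloring gives $r_2(K_{t,t,t})\ge2^t$. So a factor of two remains in the exponent, exactly as for $b_2(t)$. Likewise, making one pair random and the other two complete shows that Corollary~\ref{cor:density} fails for $n\le\gamma^{-t/2}$.

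Two questions seem more accessible than closing this gap. If Lemma~\ref{lem:two} holds with $\log(1/d)$ in place of $\kappa(d)$, then Corollary~\ref{cor:ramsey} extends to every fixed $q$. We also do not know whether Corollary~\ref{cor:density} holds, with the same exponent, for blow-ups of every fixed graph.

\end{document}
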